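\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cc}{\mathfrak c}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Con}{Con}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\GL}{GL}

\title{A finitely presented group with the maximal number of asymptotic cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct an explicit finitely presented linear group whose asymptotic cones have at least continuum many pairwise non-isomorphic fundamental groups. This answers a question of Sapir. The exact number is $2^{\aleph_0}$ if the Continuum Hypothesis holds and $2^{2^{\aleph_0}}$ if it fails. In either case no finitely generated group has more cones, even up to isometry.
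\end{abstract}

\section{Introduction}

An asymptotic cone $\Con^\omega(\Gamma,(d_n))$ of a finitely generated group $\Gamma$ depends on a non-principal ultrafilter $\omega$ on $\N$ and on scaling constants $d_n\to\infty$. Gromov \cite{Gr} asked whether a finitely generated, or finitely presented, group can have two non-homeomorphic cones. Write $\cc=2^{\aleph_0}$, and write CH for the Continuum Hypothesis.

\paragraph{Previous results.}
Thomas and Veli\v ckovi\'c \cite{TV} found a finitely generated group with two non-homeomorphic cones. Dru\c tu and Sapir \cite{DS} found one whose cones have $\cc$ different fundamental groups. These groups are not finitely presented. For finitely presented groups the best results I know are the following.
\begin{itemize}
\item Kramer, Shelah, Tent and Thomas \cite{KSTT} proved that a uniform lattice in $\mathrm{SL}_3(\R)$ has $2^{\cc}$ cones up to homeomorphism if CH fails, but only one if CH holds. These cones are all contractible. They also proved that under CH a finitely generated group has at most $\cc$ cones up to isometry.
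\item Ol'shanskii and Sapir \cite{OS} constructed, in ZFC, a group with two cones having different fundamental groups, one of them trivial.
\item Osin and Ould Houcine \cite{OO} constructed, in ZFC, a group with a countably infinite family of non-homeomorphic cones. These are distinguished by the number of points needed to disconnect them.
\end{itemize}
Sapir \cite[Problem 2.1]{Sa} asked whether, assuming CH, a finitely presented group can have continuum many cones.

\paragraph{New results.}
We answer this question, and replace the number two in \cite{OS} by the largest possible number.

\begin{theorem}\label{main}
There is a finitely presented group $G$ with the following properties.
\begin{enumerate}
\item[(a)] There are $\cc$ scaling sequences such that cones of $G$ taken with different sequences have non-isomorphic fundamental groups, whatever ultrafilters are used.
\item[(b)] The number of isomorphism types of fundamental groups of cones of $G$ is $\cc$ if CH holds and $2^{\cc}$ if CH fails. This remains true if one only allows $d_n=n$. In either case no finitely generated group has more cones up to isometry.
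\item[(c)] $G$ is an HNN extension of a torsion-free polycyclic group. It has a finite classifying space and embeds in $\GL_N(\Z)$ for some $N$.
\end{enumerate}
\end{theorem}

The construction uses neither $S$-machines nor Higman embeddings. Unlike the group in \cite{OS}, our group has no simply connected cone.

Theorem \ref{main} follows from a rigidity theorem. Rounding the $d_n$ does not change the cone, so we assume that they are positive integers. Let $d$ be the class of $(d_n)$ in the ultrapower ${}^*\Z=\Z^\N/\omega$, and put
\[
I=\{k\in{}^*\Z: |k|\le jd\text{ for some }j\in\N\},\qquad
R=\{k\in{}^*\Z: |k|\le d^j\text{ for some }j\in\N\}.
\]
Expansion in base $d$ shows that $R$ is the subring generated by $I$. Primes will mark the objects attached to a second choice $\omega',(d_n')$.

\begin{theorem}\label{rigid}
If $\pi_1\Con^\omega(G,(d_n))$ and $\pi_1\Con^{\omega'}(G,(d'_n))$ are isomorphic as abstract groups, then there is an isomorphism of ordered rings $R\to R'$ taking $I$ onto $I'$.
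\end{theorem}

\paragraph{Method.}
The group $G$ has an exponentially distorted normal subgroup $Z\cong\Z^2$ on which it acts by unipotent matrices. The cone of $G$ is a generalized covering of a product of two spaces, and the deck group $C$ is the cone of $Z$. So the fundamental group is a fibre product over $C$, and $C$ can be recovered from it. Commutation in the fundamental group detects the lines in $C$ whose slopes lie in $I$. These lines determine $R$ and $I$.

Central extensions were used to produce coverings of cones in \cite{OOS,OO}. Our Lemma \ref{holonomy} adapts a theorem of Cornulier and Tessera \cite{CT} on central subgroups with ultrametric cones. The idea of distinguishing cones by an associated field appears in \cite{KSTT}.

\paragraph{Conventions.}
A star denotes the ultrapower along $\omega$, and $\st$ is the standard part. An \emph{internal} path, subgraph or sum is one represented by a sequence of ordinary ones. Identities and inequalities pass to internal objects by \L o\'s's theorem. We write $a=O(d)$ if $|a|\le jd$ for some $j\in\N$, and $a=o(d)$ if $a/d$ is infinitesimal.

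The cone $\Con(\Gamma)$ consists of the elements of ${}^*\Gamma$ of word length $O(d)$, modulo distance $o(d)$, with metric $\st(|g^{-1}g'|_\Gamma/d)$. It is complete and geodesic, and is based at $[1]$. An internal edge path in the Cayley graph is \emph{admissible} if its length and its distance from $1$ are $O(d)$. Such a path has a Lipschitz limit path in the cone.

\section{The group}

Vectors are columns, and $|\cdot|$ without a subscript is the sup norm. Let
\[
A=\begin{pmatrix}2&1\\1&1\end{pmatrix},\qquad U=\begin{pmatrix}1&0\\1&1\end{pmatrix}.
\]
Let $H\le\GL_5(\Z)$ be the group of block matrices
\[
[m,B,x,v]=\begin{pmatrix}1_2&B&v\\0&A^m&x\\0&0&1\end{pmatrix},
\qquad m\in\Z,\quad B\in M_2(\Z),\quad x,v\in\Z^2 .
\]
The subgroup $Z=\{[0,0,0,v]\}$ is central, and we identify it with $\Z^2$. Put $z=(1,0)\in Z$. Conjugation by $\mathrm{diag}(U,1_3)$ is the automorphism
\[
\theta[m,B,x,v]=[m,UB,x,Uv].
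\]
Let $H_0\le H$ consist of the elements for which the second rows of $B$ and $v$ vanish. Then $H_0\cap Z=\langle z\rangle$. Put $S=H_0/\langle z\rangle$. Define
\begin{align*}
D&=(H\times H_0\times H_0)\big/\big\langle (z,z^{-1},1),\ (z,1,z^{-1})\big\rangle,\\
G&=\langle D,t\mid tgt^{-1}=\theta(g)\ \text{ for } g\in H\rangle .
\end{align*}
Here $H$ is identified with the first factor, which embeds in $D$. Let $H_1,H_2$ be the images of the other two factors.

We have $D/H=S\times S$, so $D$ and $H$ are poly-$\Z$ groups. Hence $G$ is finitely presented and has a finite classifying space. The subgroups $H$ and $Z$ are normal in $G$. Put $\bar H=H/Z$ and $\bar G=G/Z$. Since $D/Z=\bar H\times S\times S$, the presentation gives
\[
Q:=G/H=(S\times S)*\langle t\rangle,\qquad \bar G=\bar H\rtimes Q .
\]
Let $\chi$ denote the exponent sum of $t$, on $G$ or on $Q$. An element $q\in Q$ acts on $\bar H$ as $\theta^{\chi(q)}$, and
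\begin{equation}\label{conj}
gvg^{-1}=U^{\chi(g)}v\qquad(g\in G,\ v\in Z).
\end{equation}

\begin{lemma}\label{linear}
There is a homomorphism $G\to\GL_9(\Z)$ which is injective on $H$ and in which the coordinates of $v\in Z$ appear as entries of its image. Moreover, $G$ embeds in some $\GL_N(\Z)$.
\end{lemma}

\begin{proof}
Use five blocks of sizes $2,2,2,2,1$. Place the three factors of $H\times H_0\times H_0$ in the block rows and columns $(1,2,5)$, $(1,3,5)$, $(1,4,5)$ respectively, with the identity elsewhere. If $g,g'$ come from different factors then $(g-1)(g'-1)=0$, so the factors commute. The three copies of $z$ have the same image. Sending $t$ to $\mathrm{diag}(U,1_7)$ gives the required homomorphism.

It follows that $G$ embeds in $\GL_9(\Z)\times Q$. The group $S=\Z^4\rtimes\Z$ embeds in $\GL_5(\Z)$. A free product of two groups linear over $\Z$ is linear over $\Z$ \cite{DGK}, so $Q$ is too.
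\end{proof}

This proves Theorem \ref{main}(c).

Generate $G$ by $t$ and finite generating sets of $H,H_1,H_2$. We use the corresponding labelled generators in the subgroups and quotients above. Thus the Cayley graph of $G$ covers that of $\bar G$ with deck group $Z$, and the latter graph contains the Cayley graphs of $\bar H$ and $Q$.

Put $s=[1,0,0,0]$. Then $\bar H=\Z^6\rtimes\langle s\rangle$, where $\Z^6$ consists of the pairs $(B,x)$ and $s$ acts by $\mathcal A(B,x)=(BA^{-1},Ax)$. The symbols $\asymp$ and $\lesssim$ mean equality and inequality up to positive multiplicative constants.

\begin{lemma}\label{length}
For $v\in Z$, $w\in\Z^6$, $m,n\in\Z$, $g\in\bar H$ and $q\in Q$,
\begin{gather*}
|v|_G\asymp|v|_H\asymp\log(1+|v|),\qquad |z^n|_{H_0}\lesssim\log(1+|n|),\\
|ws^m|_{\bar H}\asymp\log(1+|w|)+|m|,\qquad |gq|_{\bar G}\asymp|g|_{\bar H}+|q|_Q .
\end{gather*}
\end{lemma}

\begin{proof}
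Let $a_j$ be the trace of $A^j$. Then $a_1=3$ and $2a_j\le a_{j+1}\le3a_j$ for $j\ge1$. By Cayley--Hamilton, $\mathcal A^j+\mathcal A^{-j}$ is multiplication by $a_j$. The greedy algorithm writes each $n\ge1$ as $c_0+\sum_{j=1}^Jc_ja_j$ with $c_j\in\{0,1,2\}$ and $J\lesssim\log(1+n)$. For a basis vector $u$ of $\Z^6$ we get
\[
nu=c_0u+\sum_{j=1}^J c_j\mathcal A^ju+\sum_{j=1}^J c_j\mathcal A^{-j}u .
\]
The first sum is represented by the word $su^{c_1}su^{c_2}\cdots su^{c_J}s^{-J}$, and the second by the same word with $s^{-1}$ in place of $s$. Hence $|w|_{\bar H}\lesssim\log(1+|w|)$. The same argument applies to $\Z^4\le S$.

The commutator of $[0,B,0,0]$ and $[0,0,x,0]$ is $[0,0,0,Bx]$, and it depends only on the two elements modulo $Z$. Taking $x=(1,0)$ and $B$ with columns $v,0$ gives the upper bounds for $|v|_H$ and $|z^n|_{H_0}$. The other upper bounds follow.

Matrix entries grow at most exponentially with word length, so Lemma \ref{linear} gives the lower bound for $|v|_G$. Finally, $\bar G=\Z^6\rtimes(\langle s\rangle\times Q)$. So if $ws^mq$ has length $r$, then $|m|$, $|q|_Q$ and $\log(1+|w|)$ are all $\lesssim r$.
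\end{proof}

Fix $\kappa\ge1$ such that
\begin{equation}\label{kappa}
\kappa^{-1}\log(1+|v|)\le|v|_G\le\kappa\log(1+|v|)\qquad(v\in Z).
\end{equation}

\section{The fundamental group is a fibre product}

Fix $\omega$ and $d$, and let $F$ be the field of fractions of $R$. Define
\[
V=\frac{\{n\in{}^*\Z:\log(1+|n|)=O(d)\}}{\{n\in{}^*\Z:\log(1+|n|)=o(d)\}},
\qquad \|[n]\|=\st\frac{\log(1+|n|)}d .
\]
This is a non-zero abelian group, and $\|x+y\|\le\max(\|x\|,\|y\|)$. If $0\ne k\in R$ then $\log|k|=o(d)$. So multiplication by $k$ preserves $\|\cdot\|$, and it is surjective by division with remainder. Therefore $V$ is an $F$-vector space, and
\begin{equation}\label{norm}
\|\lambda x\|=\|x\|\qquad(\lambda\in F^\times,\ x\in V).
\end{equation}
Since $F\ne\Q$, we have $\dim_\Q V\ge2$.

Let $C=V\oplus V$ with the maximum norm. For real $\eps>0$, the closed $\eps$-balls $V_\eps\subset V$ and $C_\eps\subset C$ about $0$ are $F$-subspaces. For $k\in I$ put
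\[
L_k=\{(x,kx):x\in V\}\le C .
\]
Then $C=L_k\oplus L_l$ whenever $k\neq l$. Finally put
\[
X=\Con(G),\quad Y=\Con(\bar G),\quad Y_H=\Con(\bar H),\quad Y_Q=\Con(Q),
\]
and $P_H=\pi_1(Y_H)$, $P_Q=\pi_1(Y_Q)$.

\begin{lemma}\label{product}
The map $([g],[q])\mapsto[gq]$ is a bi-Lipschitz homeomorphism $Y_H\times Y_Q\to Y$. In particular, $\pi_1(Y)=P_H\times P_Q$.
\end{lemma}

\begin{proof}
By Lemma \ref{length}, $gq$ has length $O(d)$ exactly when $g$ and $q$ do. We have
\[
(gq)^{-1}(g'q')=\theta^{-\chi(q)}(g^{-1}g')\cdot q^{-1}q' .
\]
The automorphism $\theta^k$ fixes $s$. For $w\in\Z^6$, it changes $\log(1+|w|)$ by at most $\log(1+|k|)$, which is $o(d)$ for $k\in I$. By Lemma \ref{length}, the length of the displayed element is therefore comparable to $|g^{-1}g'|_{\bar H}+|q^{-1}q'|_Q$, up to an additive error $o(d)$.
\end{proof}

Let $\gamma$ be a closed edge path in the Cayley graph of $\bar G$. Its label represents some $v\in Z$, and a lift starting at $g\in G$ ends at $(gvg^{-1})g$. Put $\hol(\gamma)=gvg^{-1}$. This is the monodromy of a regular covering with abelian deck group, so it defines a homomorphism from the group of $1$-cycles to $Z$.

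\begin{lemma}\label{holonomy}
One can assign to every loop $\alpha$ in $Y$ an element $h(\alpha)\in C$, invariant under free homotopy, with the following properties.
\begin{enumerate}
\item[(a)] $h:\pi_1(Y)\to C$ is a homomorphism with kernel isomorphic to $\pi_1(X)$.
\item[(b)] Replacing a subpath $\eta$ of $\alpha$ by a path $\eta'$ with the same endpoints changes $h(\alpha)$ by an element of $C_{4\kappa\delta}$, provided $\eta\cup\eta'$ has diameter at most $\delta$.
\item[(c)] If $\alpha$ is the limit of an admissible closed path $\gamma$, then $h(\alpha)=[\hol(\gamma)]$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $g\in{}^*G$ has length $O(d)$ and $v\in{}^*Z$, then \eqref{conj} gives
$\log(1+|g^{-1}vg|)=\log(1+|v|)+o(d)$.
By \eqref{kappa}, left multiplication therefore induces an isometric action of $C$ on $X$ with
\begin{equation}\label{move}
\kappa^{-1}\|c\|\le\dist(x,cx)\le\kappa\|c\|\qquad(x\in X,\ c\in C).
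\end{equation}
The word metric of $\bar G$ is the quotient metric. So the natural map $p:X\to Y$ is onto, and $\dist(px,px')=\min_{c\in C}\dist(x,cx')$. In particular the fibres of $p$ are the $C$-orbits.

Give $X_\eps=X/C_\eps$ the distance between orbits. By \eqref{move} and the ultrametric inequality, distinct points in a fibre of $X_\eps\to Y$ are more than $\eps/\kappa$ apart. In particular this distance is a metric. The map $X_\eps\to Y$ sends open balls onto open balls of the same radius. It is therefore a covering, and open balls of radius $\eps/(2\kappa)$ are evenly covered.

Let $f$ be a continuous map from an interval or a square to $Y$, with a prescribed lift to $X$ at one point. It has unique lifts $f_\eps$ to the spaces $X_\eps$, and these are compatible. For each $u$ in the domain, the orbits $f_\eps(u)$ are nested closed subsets of $X$ of diameter at most $\kappa\eps$. Since $X$ is complete, they have a single common point $\tilde f(u)$. For every $\eps$,
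\[
\dist(\tilde f(u),\tilde f(u'))\le\dist(f_\eps(u),f_\eps(u'))+\kappa\eps ,
\]
so $\tilde f$ is continuous. Thus paths and homotopies of paths lift uniquely through $p$.

Define $h(\alpha)$ by $\tilde\alpha(1)=h(\alpha)\tilde\alpha(0)$. Since $C$ is abelian and acts freely, this is well defined and independent of the lift. Homotopy invariance and (a) now follow exactly as for a regular covering. For (c), lift $\gamma$ to the Cayley graph of $G$ and take the limit.

In (b), the change is $h(\eta'\eta^{-1})$. For $\eps=4\kappa\delta$ this loop lies in an evenly covered ball, so its lifts to $X_\eps$ are closed. Hence $h(\eta'\eta^{-1})\in C_\eps$.
\end{proof}

We conclude that $\pi_1(X)$ is isomorphic to
\begin{equation}\label{Pi}
\Pi=\{(\alpha,\beta)\in P_H\times P_Q: h(\alpha)+h(\beta)=0\}.
\end{equation}

\begin{lemma}\label{onto}
For $k\in I$, any two elements of $L_k$ are the images under $h$ of two commuting elements of $P_Q$. Moreover, $h(P_H)=h(P_Q)=C$.
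\end{lemma}

\begin{proof}
Let $[n_1],[n_2]\in V$. By Lemma \ref{length}, $z^{n_i}$ is represented by an internal word of length $O(d)$ in the generators of $H_i$. These two words give loops in the two factors of $\Con(S)\times\Con(S)$, and such loops commute. Map the loops to $Y_Q$ by the map $y\mapsto t^ky$, and join both to the base point by the same path. We obtain commuting elements of $P_Q$. By Lemma \ref{holonomy}(c), their images are $[t^kz^{n_i}t^{-k}]=([n_i],k[n_i])$.

Hence $h(P_Q)\supseteq L_0+L_1=C$. Similarly, for each $[v]\in C$ the element $v$ is represented by a word of length $O(d)$ in the generators of $H$. This gives a loop in $Y_H$ with image $[v]$.
\end{proof}

\section{Commutation in the two factors}

Call a group \emph{prime} if, for any two non-trivial elements $\alpha$ and $\beta$, some conjugate of $\beta$ does not commute with $\alpha$. In what follows, \emph{independent} means linearly independent over $\Q$.

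We use two classical facts.
\begin{itemize}
\item A compact metric space which maps continuously to $\R$ with totally disconnected fibres has dimension at most one \cite[Theorem VI 7]{HW}.
\item The fundamental group of a one-dimensional Peano continuum is locally free \cite{CF,CC}.
\end{itemize}
For earlier arguments of this kind about cones of solvable groups, see \cite{Bu}.

\begin{lemma}\label{PH}
Two commuting elements of $P_H$ generate a cyclic group, and $P_H$ is prime.
\end{lemma}

\begin{proof}
The homomorphism $ws^m\mapsto m$ induces a continuous map $Y_H\to\R$. By Lemma \ref{length}, its fibre over $0$ is bi-Lipschitz equivalent to the ultrametric space $V^6$. The other fibres are translates of this one. So every compact subset of $Y_H$ has dimension at most one.

Suppose finitely many elements of $P_H$ satisfy finitely many relations. The images of representing loops, together with those of null-homotopies of the relations, form a Peano continuum of dimension at most one. Hence the given elements are the images, under a homomorphism, of elements of a free group satisfying the same relations. This proves the first assertion.

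Suppose $\alpha,\beta\ne1$ and $\alpha$ commutes with all conjugates of $\beta$. By Lemma \ref{onto}, choose $\gamma_1,\gamma_2\in P_H$ with $h(\gamma_1),h(\gamma_2)$ independent. Lift these four elements to a free group, keeping the relations $[\alpha,\beta]=[\alpha,\gamma_i\beta\gamma_i^{-1}]=1$. In a free group, centralizers of non-trivial elements are cyclic and malnormal. So all four lifts lie in one cyclic group, contradicting independence.
\end{proof}

Let $\mathcal Q$ be the Cayley graph of $Q=(S\times S)*\langle t\rangle$. Every $t$-edge separates $\mathcal Q$. The next two lemmas exploit the resulting tree-graded structure of $Y_Q$ (see \cite{DS}), but we argue directly.

\begin{lemma}\label{PQ}
The group $P_Q$ is prime.
\end{lemma}

\begin{proof}
The line $\langle t\rangle$ in $\mathcal Q$ gives an isometric embedding $\tau:\R\to Y_Q$. Nearest point projection to this line gives a $1$-Lipschitz map $\rho:Y_Q\to\R$ with $\rho\tau=\mathrm{id}$. Since the edges of the line are separating, whenever $\rho y\ne\rho y'$ we have
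\begin{equation}\label{line}
\dist(y,y')=\dist(y,\tau\rho y)+|\rho y-\rho y'|+\dist(\tau\rho y',y').
\end{equation}

Let $\alpha,\beta$ be essential based loops, and choose $r$ with $|\rho|\le r$ on both. Put
\[
W_-=\rho^{-1}(-\infty,r],\qquad W_+=\rho^{-1}[r+1,\infty),\qquad W=W_-\cup\tau[r,r+1]\cup W_+ .
\]
By \eqref{line}, the map which is the identity on $W_\pm$ and $\tau\rho$ elsewhere is a $1$-Lipschitz retraction $Y_Q\to W$. So $\pi_1(W)$ embeds in $P_Q$. The spaces $W_\pm$ are retracts of $W$, hence path connected. The open subsets $\{\rho<r+1\}$ and $\{\rho>r\}$ of $W$ deformation retract to $W_-$ and $W_+$, and meet in an open arc. By van Kampen's theorem, $\pi_1(W)=\pi_1(W_-)*\pi_1(W_+)$.

The elements $\alpha,\beta$ are non-trivial in the first factor. The translate of $\alpha$ by $t^{\lceil(2r+1)d\rceil}$ is an essential loop in $W_+$, so the second factor contains some $\gamma\ne1$. By the normal form theorem for free products, $\alpha$ does not commute with $\gamma\beta\gamma^{-1}$.
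\end{proof}

The key step is the following converse to Lemma \ref{onto}.

\begin{lemma}\label{torus}
Let $\alpha,\beta\in P_Q$ commute, and suppose that $c=h(\alpha)$ and $c'=h(\beta)$ are independent. Then $c,c'\in L_k$ for some $k\in I$.
\end{lemma}

\begin{proof}
\emph{Step 1: decomposing $\hol$.}
Call the components of $\mathcal Q$ with its $t$-edges removed \emph{blocks}. Each block $\sigma$ is a copy of the Cayley graph of $S\times S$, and $\chi$ has a constant value $\chi(\sigma)$ on it. Since $t$-edges separate, every $1$-cycle $\gamma$ is uniquely a sum of cycles $\gamma_\sigma$ in blocks.

The label of a closed path in a block represents a power of $z$. By \eqref{conj}, we therefore have $\hol(\gamma_\sigma)=n_\sigma(\gamma)\,(1,\chi(\sigma))$, where $n_\sigma$ is an integer-valued homomorphism on cycles. Thus
\begin{equation}\label{sum}
\hol(\gamma)=\sum_\sigma n_\sigma(\gamma)\,(1,\chi(\sigma)).
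\end{equation}
If $\gamma$ is a closed path, it re-enters $\sigma$ at the vertex where it last left. So its edges in $\sigma$, taken in order, form a closed path. Let $\ell_\sigma(\gamma)$ be the length of that path. By \eqref{kappa},
\begin{equation}\label{small}
\log(1+|n_\sigma(\gamma)|)\le\kappa\,\ell_\sigma(\gamma).
\end{equation}
From now on we apply these facts to internal paths and blocks.

\emph{Step 2: discretizing a torus.}
The space $E=\Q c+\Q c'$ is finite dimensional, and its subspaces $E\cap C_\eps$ decrease to $0$ as $\eps\to0$. So $E\cap C_\eps=0$ for all small $\eps$. Fix such an $\eps$ and put $\delta=\eps/(8\kappa)$.

Since $\alpha$ and $\beta$ commute, there is a based map $f$ from the torus $T$ to $Y_Q$ taking the standard loops $a,b$ to $\alpha,\beta$. Triangulate $T$ so that $a,b$ are edge paths and the image of each triangle has diameter less than $\delta$. For each vertex $v$ choose a representative $\hat v\in{}^*Q$ of $f(v)$, taking $1$ at the base vertex. For each edge $u$ choose an internal geodesic $\hat u$ between the representatives of its endpoints. It has length less than $\delta d$.

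Each edge path $u$ in $T$ now gives an admissible path $\hat u$. Replacing edges one at a time and using Lemma \ref{holonomy}(b),(c), we get
\[
c\equiv[\hol(\hat a)],\qquad c'\equiv[\hol(\hat b)]\pmod{C_\eps}.
\]

Call a block $\sigma$ \emph{large} if $\ell_\sigma(\hat a)+\ell_\sigma(\hat b)\ge\delta d$. Since both paths have length $O(d)$, there are finitely many large blocks $\sigma_1,\dots,\sigma_r$, and $k_i=\chi(\sigma_i)\in I$. In \eqref{sum} for $\hat a$ or $\hat b$, the remaining blocks give $O(d)$ non-zero terms. By \eqref{small}, these terms are uniformly bounded by $O(d)\exp(\kappa\delta d)$. So their sum represents an element of $C_{\kappa\delta}\subseteq C_\eps$.

For an admissible closed path $\gamma$, let $\bar n_i(\gamma)$ be the class of $n_{\sigma_i}(\gamma)$ in $V/V_\eps$. By \eqref{small},
\begin{equation}\label{vanish}
\bar n_i(\gamma)=0\quad\text{if $\gamma$ has length at most }8\delta d .
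\end{equation}
In particular $u\mapsto\bar n_i(\hat u)$ vanishes on boundaries of triangles. It therefore defines a $\Q$-linear map $\nu_i:H_1(T;\Q)\to V/V_\eps$. We have shown that for $m,m'\in\Q$ and $u=m[a]+m'[b]$,
\begin{equation}\label{linearform}
mc+m'c'\equiv\sum_{i=1}^r\big(\nu_i(u),\,k_i\nu_i(u)\big)\pmod{C_\eps}.
\end{equation}

\emph{Step 3: cup products.}
We claim that for $i\ne j$ and any $\Q$-linear functionals $\lambda,\mu$ on $V/V_\eps$, the classes $\lambda\nu_i,\mu\nu_j\in H^1(T;\Q)$ have zero cup product.

Choose a $t$-edge $e$ separating $\sigma_i$ from $\sigma_j$, and an endpoint $q$ of $e$. The connected set $\hat a\cup\hat b$ meets both blocks, so it contains $e$, and $|q|_Q=O(d)$. For each vertex $v$ of $T$ choose a geodesic $g_v$ from $q$ to $\hat v$. For an edge $u$ from $v$ to $v'$ let $u^\circ$ be the closed path $g_v\hat u\,g_{v'}^{-1}$. The connecting geodesics cancel along any cycle. So the cochains
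\[
\xi_i(u)=\bar n_i(u^\circ),\qquad \xi_j(u)=\bar n_j(u^\circ)
\]
are cocycles representing $\nu_i$ and $\nu_j$.

Let $\Delta$ be a triangle. Suppose first that the path $\widehat{\partial\Delta}$ passes through $q$. Then $u^\circ$ has length at most $7\delta d$ for each side $u$ of $\Delta$, and both cocycles vanish on all three sides by \eqref{vanish}.

Otherwise $\widehat{\partial\Delta}$ lies in one component of the complement of the open edge $e$. A geodesic from $q$ to a vertex of this component uses no edge of the other component. That other component contains $\sigma_i$ or $\sigma_j$, so $\xi_i$ or $\xi_j$ vanishes on all three sides.

In both cases the simplicial cup product of $\lambda\xi_i$ and $\mu\xi_j$ vanishes on $\Delta$. This proves the claim.

\emph{Step 4: only one block contributes.}
Two classes in $H^1(T;\Q)$ have zero cup product exactly when they are linearly dependent. Suppose that $\nu_i,\nu_j\ne0$ with $i\ne j$. Choose $\lambda,\mu$ with $\lambda\nu_i,\mu\nu_j\neq0$. By Step 3 these two functionals are proportional, so they vanish on a common vector $u\ne0$.

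Any index $l$ differs from $i$ or from $j$. By Step 3 again, every functional on $V/V_\eps$ kills $\nu_l(u)$, so $\nu_l(u)=0$. Now \eqref{linearform} gives a non-zero element of $E\cap C_\eps$, a contradiction.

So at most one $\nu_i$ is non-zero. Exactly one is, because $c\notin C_\eps$. Hence $c,c'\in L_k+C_\eps$ for some $k=k(\eps)\in I$.

\emph{Step 5: letting $\eps\to0$.}
Write $c=(x,y)$. By \eqref{norm}, $\|y-k(\eps)x\|\le\eps$. Since $\|c\|>\eps$, this forces $\|x\|>\eps$. For $\eps'<\eps$ we get $\|(k(\eps)-k(\eps'))x\|\le\eps$, so $k(\eps')=k(\eps)=k$ by \eqref{norm}. Thus $\|y-kx\|\le\eps'$ for all $\eps'<\eps$, and $c\in L_k$. Likewise $c'\in L_k$.
\end{proof}

\section{Proof of Theorem \ref{rigid}}

By \eqref{Pi}, the theorem follows from the next two lemmas.

\begin{lemma}\label{lines}
An isomorphism $\Pi\to\Pi'$ induces an additive isomorphism $\Phi:C\to C'$ which maps the family $\{L_k:k\in I\}$ onto the family $\{L'_k:k\in I'\}$.
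\end{lemma}

\begin{proof}
We describe $C$ and the subgroups $L_k$ in terms of the abstract group $\Pi$.

By Lemma \ref{onto}, $\Pi$ projects onto both $P_H$ and $P_Q$. These groups are non-trivial and prime, hence non-abelian. So the kernels $N_H\le P_H$ and $N_Q\le P_Q$ of $h$ are non-trivial.

Let $\mathcal D$ be the set of $g\in\Pi$ such that some non-trivial element of $\Pi$ commutes with all conjugates of $g$. Then
\[
\mathcal D=(N_H\times1)\cup(1\times N_Q).
\]
Indeed, the two subgroups on the right are non-trivial, normal, and commute with each other, so they lie in $\mathcal D$. Any other $g\in\Pi$ has both coordinates non-trivial. By primeness of both factors, only the identity commutes with all conjugates of such a $g$.

The map $\eta:\Pi\to C$, $\eta(\alpha,\beta)=h(\beta)$, is onto and has kernel $N_H\times N_Q=\langle\mathcal D\rangle$. So $C\cong\Pi/\langle\mathcal D\rangle$.

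Write $c\sim c'$ if $c,c'$ are independent and have preimages $g,g'$ under $\eta$ with $[g,g']\in\mathcal D$. The last condition says that the first coordinates of $g,g'$ commute or the second coordinates do. The first coordinates have independent images $-c,-c'$, so they cannot commute, by Lemma \ref{PH}. By Lemmas \ref{onto} and \ref{torus}, $c\sim c'$ therefore holds exactly when $c,c'$ are independent and lie in a common $L_k$.

Distinct subgroups $L_k$ intersect trivially, and $\dim_\Q L_k\ge2$. So the $L_k$ are precisely the sets $\Q c\cup\{c':c\sim c'\}$, where $c$ ranges over the elements related to at least one $c'$.
\end{proof}

The next proof begins with the classical construction of the kernel of a translation plane \cite{An}.

\begin{lemma}\label{ring}
Given $\Phi$ as in Lemma \ref{lines}, there is an isomorphism of ordered fields $\psi:F\to F'$ with $\psi(I)=I'$, and hence $\psi(R)=R'$.
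\end{lemma}

\begin{proof}
Consider the ring of additive endomorphisms of $C$ which map each $L_k$ into itself. An endomorphism $(x,y)\mapsto(f_1x+f_2y,\ f_3x+f_4y)$ belongs to it exactly when
\[
f_3+f_4k=kf_1+kf_2k\qquad(k\in I).
\]
The cases $k=0,1,-1$ give $f_2=f_3=0$ and $f_1=f_4$. The other cases say that $f_1$ commutes with $I$, that is, $f_1$ is $F$-linear. So the ring is $\mathrm{End}_F(V)$ acting diagonally, and its centre is $F$. Conjugation by $\Phi$ thus gives a field isomorphism $\psi:F\to F'$ with
\[
\Phi(\lambda c)=\psi(\lambda)\Phi(c)\qquad(\lambda\in F,\ c\in C).
\]
By Lagrange's theorem and the convexity of $R$ in ${}^*\Z$, every positive element of $R$ is a sum of four squares in $R$. So the positive elements of $F$ are sums of squares, and $\psi$ preserves order.

Define a bijection $\phi:I\to I'$ by $\Phi(L_k)=L'_{\phi(k)}$. After composing $\Phi$ with the $F'$-linear shear $(x,y)\mapsto(x,y-\phi(0)x)$, we may assume $\phi(0)=0$.

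Fix $0\ne x\in V$. Write $\Phi(x,0)=(u,0)$, where $u\ne0$, and $\Phi(0,x)=(v,w)$. Then
\[
\Phi(x,kx)=(u+\psi(k)v,\ \psi(k)w)\in L'_{\phi(k)} .
\]
Choose an $F'$-linear functional on $V'$ taking $u$ to $1$, and let $a,b$ be its values on $v,w$. We obtain
\[
b\,\psi(k)=\phi(k)\,(1+a\,\psi(k))\qquad(k\in I).
\]
If $b=0$, then $k=\pm1$ would give $1+a=1-a=0$. So $b\neq0$, and
\[
\frac1{\phi(k)}=\frac1b\Big(\frac1{\psi(k)}+a\Big)\qquad(k\in I\setminus\{0\}).
\]
As $k$ ranges over $I\setminus\{0\}$, both $1/\phi(k)$ and $1/\psi(k)$ have least value $-1$ and greatest value $1$. So the affine map $y\mapsto(y+a)/b$ preserves $\{-1,1\}$. Hence $a=0$ and $b=\pm1$. Thus $\phi=b\psi$ on $I$, and $\psi(I)=I'$.
\end{proof}

\section{Proof of Theorem \ref{main}}

Let $e=\lfloor\log_2d\rfloor\in{}^*\N$. Its residues modulo the ordinary positive integers define an element $\hat e$ of the profinite completion $\widehat\Z$.

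\begin{lemma}\label{invariant}
If $\Pi\cong\Pi'$, then $\hat e-\hat e'\in\Z$.
\end{lemma}

\begin{proof}
Let $\psi:R\to R'$ be given by Theorem \ref{rigid}. By convexity, divisibility in $R$ agrees with divisibility in ${}^*\Z$, and similarly for $R'$. A positive element is a power of $2$ exactly when all its divisors greater than $1$ are even. So $\psi(2^e)=2^f$ for some nonstandard integer $f$.

The multiples $j2^e$, $j\in\N$, are cofinal in $I$. So the multiples $j2^f$ are cofinal in $I'$, as are the multiples $j2^{e'}$. Hence $f-e'\in\Z$.

For each ordinary integer $m\ge2$, the map $\psi$ preserves residues modulo $2^m-1$. The residue of $2^e$ modulo $2^m-1$ determines the residue of $e$ modulo $m$. Therefore $\hat f=\hat e$.
\end{proof}

\paragraph{Proof of (a).}
The group $\widehat\Z/\Z$ has cardinality $\cc$. Choose a representative $\zeta$ of each class, and a strictly increasing sequence of positive integers $e_n(\zeta)$ with $e_n(\zeta)\equiv\zeta\pmod{n!}$. For $d_n=2^{e_n(\zeta)}$ and every $\omega$ we have $\hat e=\zeta$. Now apply Lemma \ref{invariant}.

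\paragraph{Proof of (b).}
Take $d_n=n$. If $\omega$ contains the set $\{2^{e_j(\zeta)}:j\in\N\}$, then again $\hat e=\zeta$. This gives at least $\cc$ fundamental groups.

Suppose that CH fails. Farah and Shelah \cite{FS} prove the following ultraproduct version of their Theorem 1. If $M_n$ are structures of cardinality at most $\cc$, and one fixed formula linearly orders a set of $n$ tuples in $M_n$ for every $n$, then the ultraproducts $\prod_\omega M_n$ have $2^{\cc}$ isomorphism types as $\omega$ varies. In particular there are $2^{\cc}$ non-isomorphic linear orders $\prod_\omega(\{0,\dots,n\},<)$.

Each of these orders is the interval $[0,d]$ of the corresponding $I$. By Theorem \ref{rigid}, the group $\Pi$ determines the ordered set $I$ up to isomorphism, and $I$ has at most $\cc$ intervals $[0,k]$. So each isomorphism type of $\Pi$ accounts for at most $\cc$ of the orders. Since $2^{\cc}>\cc$, there are $2^{\cc}$ isomorphism types of $\Pi$.

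It remains to give the upper bounds, for any finitely generated group $\Gamma$. There are only $2^{\cc}$ pairs $(\omega,(d_n))$. Under CH the bound $\cc$ is due to \cite{KSTT}, and we recall why it holds for arbitrary scaling sequences. The isometry type of the cone is determined by the ultraproduct of the countable two-sorted structures $(\Gamma,\N;\ \cdot\,,|\cdot|_\Gamma,+,<,d_n)$. Under CH this ultraproduct is saturated of cardinality $\aleph_1$, so it is determined by its first-order theory. There are at most $\cc$ such theories.

Part (c) was proved in Section 2, so the proof is complete. \qed

\end{document}
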